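\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{Liouville theorems for the parabolic Lane--Emden system\\ up to the critical hyperbola}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative ancient solutions of
$$
\partial_t u=\Delta u+v^p,\qquad \partial_t v=\Delta v+u^q,\qquad x\in\R^N,\ \ t<0,
$$
where $p,q\ge1$ and $pq>1$. For $N\ge32$ we prove that all such solutions are independent of $x$ if and only if $(p,q)$ lies below the critical hyperbola. On the hyperbola the same conclusion holds for solutions of type~I. As a consequence we determine the exact blow-up rate, including its constant. We also prove that bounded backward self-similar profiles are constant on and below the hyperbola if $N\ge8$, and in every dimension if they are radially nonincreasing. The main tool is a Pohozaev identity in similarity variables in which the non-variational term has a sign.
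\end{abstract}

\section{Introduction}
We consider nonnegative classical solutions of the weakly coupled system
\begin{equation}\label{sys}
\partial_t u=\Delta u+v^p,\qquad \partial_t v=\Delta v+u^q,\qquad x\in\R^N,
\end{equation}
where $p,q\ge1$ and $pq>1$. Put
$$
\alpha:=\frac{p+1}{pq-1},\qquad \beta:=\frac{q+1}{pq-1},
$$
and define $\Gamma_1,\Gamma_2>0$ by $\Gamma_2^p=\alpha\Gamma_1$ and $\Gamma_1^q=\beta\Gamma_2$. Then \eqref{sys} has the solutions
\begin{equation}\label{ode}
\left(\Gamma_1(T-t)^{-\alpha},\ \Gamma_2(T-t)^{-\beta}\right).
\end{equation}
A solution that blows up at time $T$ is of \emph{type I} if it is bounded by a constant multiple of \eqref{ode}. A solution in $\R^N\times(-\infty,0)$ is called \emph{ancient}, and it is of type~I if the same bound holds with $T=0$. Ancient solutions arise as limits of rescalings at a singularity, so their classification decides whether \eqref{ode} is the only mechanism of blow-up. The natural threshold is the critical hyperbola
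$$
\frac1{p+1}+\frac1{q+1}=\frac{N-2}{N},\qquad\mbox{that is,}\qquad \alpha+\beta=\frac{N-2}{2}.
$$
We say that $(p,q)$ lies \emph{below} it if $\alpha+\beta>(N-2)/2$. The following results are known.
\begin{itemize}
\item[(A)] For the scalar equation $\partial_tu=\Delta u+u^p$, bounded self-similar profiles are constant if $(N-2)p\le N+2$ (Giga and Kohn \cite{GK}). If $(N-2)p<N+2$, then ancient solutions of type~I are independent of $x$ (Merle and Zaag \cite{MZ}), and every ancient solution is of type~I (Quittner \cite{Q}).
\item[(B)] For \eqref{sys}, blow-up is of type~I if $\max\{\alpha,\beta\}\ge N/2$ (see \cite{AHV,CF,FS}). For all $pq>1$, Ishige, Kawakami and Sier\.z\c{e}ga \cite{IKS} obtained lower estimates, among them $\limsup_{t\to T}(T-t)^\alpha\|u(t)\|_\infty>0$.
\item[(C)] Liouville theorems like those in (A) hold for \eqref{sys} when $(p,q)$ is sufficiently close to a subcritical point $(p_0,p_0)$ of the diagonal (Andreucci, Herrero and Vel\'azquez \cite{AHV}, Zaag \cite{Z}). Stable solutions that follow \eqref{ode} were constructed in \cite{GNZ}.
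\item[(D)] On and above the hyperbola, \eqref{sys} has positive radial stationary solutions (see \cite{SZ}). Below the hyperbola, for $N\ge2$, it has no positive stationary solution. This is the Lane--Emden conjecture, proved in the recent preprint \cite{O}.
\end{itemize}
The closest earlier results to ours are those in (C). They are perturbations of the scalar case and do not reach the hyperbola. The obstacle is that, for $p\ne q$, the system has no gradient structure and the monotonicity formula of \cite{GK} is not available.

The purpose of this paper is to prove the analogue of (A) in the optimal range of exponents when $N\ge32$. Our main result, Theorem~\ref{T2}, says that ancient solutions of type~I are independent of $x$ whenever $(p,q)$ lies on or below the hyperbola. Below the hyperbola the type~I assumption can be removed (Theorem~\ref{T3}), and the lower estimate in (B) becomes an exact limit (Theorem~\ref{T4}). For self-similar solutions we need only $N\ge8$, and no condition on $N$ if they are radially nonincreasing (Theorem~\ref{T1}). For $N\le31$ we do not obtain the classification of ancient solutions in the full range.

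We sketch the argument for $p\le q$. In the similarity variables
\begin{equation}\label{sim}
y=\frac{x}{\sqrt{-t}},\qquad s=-\log(-t),\qquad U=(-t)^\alpha u,\qquad V=(-t)^\beta v,
\end{equation}
the system becomes
\begin{equation}\label{ss}
U_s-\cL U+\alpha U=V^p,\qquad V_s-\cL V+\beta V=U^q,\qquad \cL:=\Delta-\tfrac12y\cdot\nabla .
\end{equation}
Put $\delta:=\beta-\alpha\in[0,1]$, and let $\av{\cdot}$ be the integral in $(y,s)$ against $e^{-|y|^2/4}$. Up to bounded terms, the energy identity reads
$$
2\av{U_sV_s}=-\delta\av{VU_s}.
$$
Neither side has an evident sign. We first derive a Pohozaev identity in which the terms caused by $\delta\ne0$ combine into a multiple of $\beta V^{p+1}-\alpha U^{q+1}$, and this function is nonnegative. Next, a Picone identity with the weights $V^{p-1}$ and $U^{q-1}$ shows that $\av{U_sV_s}$ and $\av{|y|^2\nabla U\cdot\nabla V}$ are coercive. Finally, a suitable multiplier shows that the harmful part of $\av{VU_s}$ carries the factor $p-1$ and is controlled by the Pohozaev terms. These three steps give $\av{U_s^2+V_s^2}<\infty$, which takes the place of a monotonicity formula.

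Section~2 contains notation and three pointwise lemmas. In Section~3 we establish the integral identities and classify self-similar solutions and ancient solutions of type~I. In Section~4 we remove the growth assumption and treat the blow-up rate. Only Section~4 uses \cite{O}.

\section{Preliminaries}
By symmetry we assume $p\le q$, so that $q>1$. We put
$$
S:=\alpha+\beta,\qquad \delta:=\beta-\alpha,\qquad \varepsilon:=2S+2-N .
$$
Thus $(p,q)$ lies on or below the hyperbola if and only if $\varepsilon\ge0$. Since $p\beta=\alpha+1$ and $q\alpha=\beta+1$, we have
\begin{equation}\label{rel}
\begin{gathered}
(p-1)\beta=1-\delta,\qquad (q-1)\alpha=1+\delta,\\
(p+1)\beta=(q+1)\alpha=S+1,\qquad pq-1=\frac{S+1}{\alpha\beta}.
\end{gathered}
\end{equation}
In particular $0\le\delta\le1$. We write $\cA:=\partial_s-\cL$. By $P(\xi,r)$ we denote the ball with center $\xi\in\R^{N+1}$ and radius $r$ for the distance $|x-x'|+|t-t'|^{1/2}$. The value of the constant $C$ may change from line to line.

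Suppose that a solution is bounded in $\R^N\times(-\infty,t_0]$ for each $t_0$ in its interval of existence. By the strong maximum principle and uniqueness, it is either zero or positive in both components. In the latter case it is smooth. If an ancient solution is independent of $x$, it tends to $(0,0)$ as $t\to-\infty$ and conserves $\beta v^{p+1}-\alpha u^{q+1}$. It is therefore zero or equal to \eqref{ode} with some $T\ge0$.

\begin{lemma}\label{Lreg}
Let $(u,v)$ be a solution of \eqref{sys} in $P(0,1)$ with $0\le u,v\le L$. Then the $x$-derivatives of $u$ and $v$ up to order three, and $\partial_t$, $\nabla\partial_t$, $\partial_t^2$ of $u$ and $v$, are bounded in $P(0,1/2)$ by $C=C(N,p,q,L)$. At the origin,
$$
|\nabla u|^2+u_t^2\le Cu,\qquad |\nabla v|^2+v_t^2\le Cv,\qquad v^{3p}\le Cu .
$$
\end{lemma}
{\bf Proof.}
We apply the interior Schauder estimates first to \eqref{sys} and then to the linear system for the first derivatives, whose coefficients $pv^{p-1}$ and $qu^{q-1}$ are H\"older continuous. This gives the first assertion. If $\partial$ is a first derivative in $x$ or $t$, then $0\le u+h\,\partial u+Ch^2$ at the origin for small $|h|$. Taking $h=\pm c\,u^{1/2}$ we get $|\partial u|^2\le Cu$, and the same holds for $v$. Similarly $0\le 2u+h^2\partial_i^2u+C|h|^3$, and $h=c\,u^{1/3}$ gives $-\partial_i^2u\le Cu^{1/3}$. Hence $v^p=u_t-\Delta u\le Cu^{1/3}$. $\Box$
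\vspace{5pt}

The next lemma is the parabolic form of a known comparison between the components of the elliptic system (see Souplet \cite{S}).
\begin{lemma}\label{Lcomp}
Let $(u,v)$ be a bounded positive solution of \eqref{sys} in $\R^N\times(-\infty,t_0]$. Then
$$
\alpha u^{q+1}\le\beta v^{p+1}.
$$
If $\delta=0$, then $u\equiv v$. If $\delta>0$ and equality holds everywhere, then $\nabla v\equiv0$.
\end{lemma}
{\bf Proof.}
Put $\sigma:=\alpha/\beta\le1$ and define $z$ by $\alpha z^{q+1}=\beta v^{p+1}$. Then $z$ is a constant multiple of $v^\sigma$, and
\begin{equation}\label{uz}
(\partial_t-\Delta)(u-z)=v^p\left[1-\Bigl(\frac uz\Bigr)^q\right]-\sigma(1-\sigma)\,z\,\frac{|\nabla v|^2}{v^2}.
\end{equation}
We have $v^p=cz^r$ with $c>0$ and $r:=1+1/\alpha\in(1,q]$. Where $u>z$, the right side of \eqref{uz} is therefore at most $-c(u^r-z^r)\le-c(u-z)^r$. The comparison principle gives $u-z\le C(t-t_1)^{-\alpha}$ for all $t_1<t$, with $C$ independent of $t_1$. Letting $t_1\to-\infty$ we get $u\le z$. If $\delta=0$, we may exchange $u$ and $v$. The last assertion follows from \eqref{uz}. $\Box$

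\begin{lemma}\label{Lvan}
Let $\mu_1,\mu_2>0$, and let $c_1,c_2$ be bounded nonnegative functions in $\R^N\times\R$. Let $w_1,w_2$ be bounded smooth functions such that
$$
\cA w_1+\mu_1w_1\le c_1w_2,\qquad \cA w_2+\mu_2w_2\le c_2w_1 .
$$
Assume one of the following.
\begin{itemize}
\item[{\rm(a)}] For every $R>0$, $w_2\le0$ in $\{|y|\le R\}$ for all sufficiently negative $s$.
\item[{\rm(b)}] $c_2\to0$ locally uniformly in $y$ as $s\to-\infty$.
\end{itemize}
Then $w_1\le0$ and $w_2\le0$.
\end{lemma}
{\bf Proof.}
Let $L>0$ be a bound for $c_1$ and $c_2$. Put $\mu:=\min\{\mu_1,\mu_2\}$ and $\lambda:=\mu/(4L)$, and fix an integer $k\ge4L/\lambda$. There is $C_k>0$ such that $-\cL|y|^{2k}\ge\frac k2|y|^{2k}-C_k$. Put
$$
\chi:=e^{-\mu(s-s_1)/4}\left(A+|y|^{2k}\right),\qquad A:=4C_k/\mu .
$$
Then $\cA\chi+\mu\chi\ge\frac\mu2\chi$ everywhere, and $\cA\chi+\mu\chi\ge(\frac\mu2+\frac k4)\chi$ where $|y|^{2k}\ge A$. Choose $s_*$ such that, for $s\le s_*$ and $|y|^{2k}\le A$, we have $w_2\le0$ in case (a) and $c_2<\lambda\mu/2$ in case (b).

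Let $s_1<s_*$. For some $\Lambda$ independent of $s_1$, the inequalities $w_1<\Lambda\chi$ and $w_2<\Lambda\lambda\chi$ hold at $s=s_1$. Suppose that one of them first fails at a time $s\le s_*$. Since $\chi\to\infty$ as $|y|\to\infty$, there is a point of contact. A contact for $w_1$ gives $\mu/2\le L\lambda=\mu/4$, which is false. A contact for $w_2$ with $|y|^{2k}\ge A$ gives $\lambda(\frac\mu2+\frac k4)\le L$, which is also false. A contact for $w_2$ with $|y|^{2k}\le A$ is excluded by the choice of $s_*$. Letting $s_1\to-\infty$, we obtain $w_1,w_2\le0$ for $s\le s_*$. The comparison principle extends this to all $s$. $\Box$

\section{Ancient solutions of type I}
In this section $\varepsilon\ge0$, $(u,v)$ is a positive ancient solution of type~I, and $(U,V)$ is given by \eqref{sim}. We have $(-t)^{\alpha+1}u_t=U_s+\frac12y\cdot\nabla U+\alpha U$. By Lemma~\ref{Lreg} and scaling, $U$, $V$ and their $y$-derivatives up to order three are bounded, and $U_s$, $V_s$, $\nabla U_s$, $\nabla V_s$ are $O(1+|y|)$. Moreover,
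\begin{equation}\label{gl}
|\nabla U|^2+\frac{U_s^2}{1+|y|^2}\le CU,\qquad |\nabla V|^2+\frac{V_s^2}{1+|y|^2}\le CV,\qquad V^{3p}\le CU .
\end{equation}
Lemma~\ref{Lcomp} gives
\begin{equation}\label{Z}
Z:=\beta V^{p+1}-\alpha U^{q+1}\ge0 .
\end{equation}

\subsection{Integral identities}
Put $\rho:=e^{-|y|^2/4}$, $m:=N-|y|^2/2$ and $\eta:=|y|^2+2\varepsilon$. Then
$$
{\rm div}(\rho y)=m\rho,\qquad \nabla m=-y,\qquad \cL\eta=\cL|y|^2=2m,\qquad m+\tfrac12\eta=2S+2 .
$$
For $s_1<s_2$ we set
$$
\av{f}:=\int_{s_1}^{s_2}\!\!\int_{\R^N}f\rho\,dy\,ds .
$$
We write $O(1)$ for a quantity that is bounded independently of $s_1$ and $s_2$. We write $f\simeq g$ if $f-g=G(s_2)-G(s_1)$ for a bounded function $G$. For solutions independent of $s$, every relation $\simeq$ below is an equality. Put
$$
D:=\av{U_sV_s},\qquad I:=\av{\nabla U\cdot\nabla V},\qquad K:=\av{U_s\,y\cdot\nabla V+V_s\,y\cdot\nabla U}.
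$$
For $\delta=0$ and solutions independent of $s$, identity \eqref{poh} below is that of Giga and Kohn \cite{GK}.

\begin{lemma}\label{Lpoh}
We have
\begin{equation}\label{en}
2D+\delta\av{VU_s}\simeq0
\end{equation}
and
\begin{equation}\label{poh}
\begin{split}
&\varepsilon I+\frac{1-\delta^2}{2}\av{|y|^2\nabla U\cdot\nabla V}+\frac\delta2\av{|y|^2Z}\\
&\qquad\simeq 2ND-(S+1)\av{|y|^2U_sV_s}-2(S+1)K .
\end{split}
\end{equation}
\end{lemma}
{\bf Proof.}
Put $B:=\av{VU_s}$, and let $B_m$, $D_m$, $I_m$ be the integrals $B$, $D$, $I$ with the additional weight $m$. Put $X:=\av{Vy\cdot\nabla U}$ and $Y:=\av{Uy\cdot\nabla V}$, so that $\av{mUV}=-X-Y$.

We multiply the two equations in \eqref{ss} by $\chi V_s$ and $\chi U_s$, respectively, and add. The choice $\chi=1$ gives \eqref{en}, and $\chi=m$ gives
\begin{equation}\label{enm}
2D_m+\delta B_m\simeq K .
\end{equation}
Next we multiply them by $\chi V$ and $\chi U$. For $\chi=1$ and $\chi=m$ we obtain
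$$
\av{V^{p+1}}=B+I+\alpha\av{UV},\qquad \av{U^{q+1}}\simeq-B+I+\beta\av{UV},
$$
\begin{equation}\label{mom}
\begin{split}
\av{mV^{p+1}}&=B_m+I_m-X-\alpha(X+Y),\\
\av{mU^{q+1}}&\simeq-B_m+I_m-Y-\beta(X+Y).
\end{split}
\end{equation}
Hence
\begin{equation}\label{Zid}
\av{Z}\simeq SB+\delta I,\qquad \av{mZ}\simeq SB_m+\delta I_m+\alpha Y-\beta X .
\end{equation}
Finally we multiply them by $y\cdot\nabla V$ and $y\cdot\nabla U$ and add. By \eqref{rel},
$$
K+2I-I_m+\alpha Y+\beta X=-\frac1{S+1}\av{m(\beta V^{p+1}+\alpha U^{q+1})}.
$$
Inserting \eqref{mom}, we find
$$
(S+1)(K+2I)-I_m+\delta B_m\simeq\delta(\alpha Y-\beta X).
$$
We eliminate $\alpha Y-\beta X$ by \eqref{Zid}, and then $\delta B_m$ by \eqref{enm}. This gives
$$
2(S+1)(K+I-D_m)\simeq(1-\delta^2)I_m+\delta\av{mZ}.
$$
Now write $m=N-|y|^2/2$ and use $\delta\av{Z}\simeq\delta^2I-2SD$, which follows from \eqref{en} and \eqref{Zid}. The result is \eqref{poh}. $\Box$
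\vspace{5pt}

We turn to the signs of the bilinear terms in \eqref{poh}. Put
$$
a:=V^{p-1},\qquad b:=U^{q-1},
$$
$$
Q_a(\Phi,\Phi'):=a\,\nabla\frac{\Phi}{a}\cdot\nabla\frac{\Phi'}{a}
+\frac{\Phi\Phi'}{2a}\left[S+(p-1)\frac{U^q}{V}+(p-1)(2-p)\frac{|\nabla V|^2}{V^2}\right].
$$
We write $Q_a(\Phi):=Q_a(\Phi,\Phi)$ and $Q_a(\nabla U):=\sum_iQ_a(\partial_iU)$. The form $Q_b$ is obtained by exchanging $(U,p,a)$ with $(V,q,b)$.

If $S\ge3$, then \eqref{rel} gives $p-1\le2/S\le2/3$ and $p-1\le\alpha/\beta$. Hence $Q_a$ is nonnegative, and $U\le Ca$ by \eqref{Z}. If $S\ge15$, then \eqref{rel} gives
\begin{equation}\label{num}
\beta\ge\frac{15}2,\qquad \alpha\beta\ge56,\qquad p-1\le\frac2{15},\qquad q-1\le pq-1\le\frac27 .
\end{equation}
Hence $Q_b$ is nonnegative, and $V\le Cb$ by \eqref{gl}, because $3p(q-1)\le1$. In view of \eqref{gl} we obtain
\begin{equation}\label{bd}
\begin{split}
(U^2+|\nabla U|^2+U_s^2)/a&\le C(1+|y|^2)\qquad\mbox{if }S\ge3,\\
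(|\nabla V|^2+V_s^2)/b&\le C(1+|y|^2)\qquad\mbox{if }S\ge15 .
\end{split}
\end{equation}

\begin{lemma}\label{Lpic}
Let $S\ge3$. Then all of the following integrals are finite, and
\begin{align}
pD&\simeq\av{Q_a(U_s)}-\tfrac12\av{U_s^2/a},\label{p1}\\
p\av{|y|^2U_sV_s}&\simeq\av{|y|^2Q_a(U_s)}-N\av{U_s^2/a},\label{p2}\\
pI&\simeq\av{Q_a(\nabla U)},\label{p3}\\
p\av{\eta\nabla U\cdot\nabla V}&\simeq\av{\eta Q_a(\nabla U)}-\av{m|\nabla U|^2/a},\label{p4}\\
pK&\simeq2\textstyle\sum_i\av{y_iQ_a(U_s,\partial_iU)}.\label{p5}
\end{align}
If $S\ge15$, the same holds with $(U,p,a)$ and $(V,q,b)$ exchanged.
\end{lemma}
{\bf Proof.}
Let $(\Phi,\Psi,j)$ be $(U_s,V_s,0)$ or $(\partial_iU,\partial_iV,1)$. Differentiating \eqref{ss} gives $\cA\Phi+(\alpha+j/2)\Phi=pa\Psi$. Let $(\Phi',\Psi',j')$ be a second such triple. We use Picone's identity
\begin{equation}\label{picone}
\cA\frac{\Phi\Phi'}{a}=\frac{\Phi'\cA\Phi+\Phi\cA\Phi'}{a}-\frac{\Phi\Phi'}{a^2}\cA a-2a\,\nabla\frac\Phi a\cdot\nabla\frac{\Phi'}a
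\end{equation}
together with
$$
\frac{\cA a}{a}=(p-1)\left[\frac{U^q}V-\beta+(2-p)\frac{|\nabla V|^2}{V^2}\right],\qquad 2\alpha-(p-1)\beta=S-1 .
$$
They give
$$
\frac p2(\Phi\Psi'+\Phi'\Psi)=Q_a(\Phi,\Phi')+\frac12\left(\cA+\frac{j+j'}2-1\right)\frac{\Phi\Phi'}{a}.
$$
We integrate this against $\chi\rho$, where $\chi$ is $1$, $|y|^2$, $\eta$ or $y_i$, times a spatial cut-off function, and we move $\cL$ onto the test function. By \eqref{bd}, the last term converges when the cut-off is removed, and the terms at $s=s_1,s_2$ are bounded. The integrals of $Q_a(\Phi)$ converge by monotone convergence, and the mixed ones then converge by the Cauchy--Schwarz inequality. Since $\cL|y|^2=2m$ and $\cL y_i=-y_i/2$, we obtain \eqref{p1}--\eqref{p5}. For $Q_b$ the proof is the same, because $2\beta-(q-1)\alpha=S-1$. $\Box$

\begin{lemma}\label{Lhar}
Let $S\ge3$ and $h_p:=1+\frac{p-1}{2(2-p)}$. Let $\Phi$ be $U_s$ or $\partial_iU$, and put $F:=\Phi^2/a$. Then
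\begin{align}
\av{\eta Q_a(\Phi)}&\ge\av{\left(\lambda m-\lambda^2h_p+\tfrac S2\eta\right)F}\qquad\mbox{for all }\lambda>0,\label{h0}\\
\av{\eta Q_a(\Phi)}&\ge\left((2-h_p)S^2+2S\right)\av{F},\label{h1}\\
\av{Q_a(\Phi)}&\ge(2-h_p)S^2\av{F/\eta},\label{h2}\\
|\nabla\Phi|^2/a&\le\frac p{2-p}\,Q_a(\Phi).\label{h3}
\end{align}
If $S\ge15$, the same holds with $(U,p,a)$ and $(V,q,b)$ exchanged.
\end{lemma}
{\bf Proof.}
Put $\theta:=p-1$, $H:=\Phi\nabla V/V$ and $G:=\nabla\Phi-\theta H$. Then
$$
Q':=Q_a(\Phi)-\frac S2F\ge\frac1a\left(|G|^2+\frac{\theta(1-\theta)}2|H|^2\right),\qquad \nabla F=\frac\Phi a(2G+\theta H).
$$
The Cauchy--Schwarz inequality gives \eqref{h3} and $|\nabla F|^2\le4h_pFQ'$. Therefore
$$
\lambda\av{mF}=-\lambda\av{y\cdot\nabla F}\le\av{|y|^2Q'}+\lambda^2h_p\av{F}.
$$
Since $|y|^2\le\eta$, this proves \eqref{h0}. The choice $\lambda=S$ gives \eqref{h1}. Next, ${\rm div}(\rho y/\eta)\ge\rho(m-2)/\eta$, so that
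$$
S\av{(m-2)F/\eta}\le-S\av{y\cdot\nabla F/\eta}\le\av{Q'}+h_pS^2\av{F/\eta}.
$$
(If $\varepsilon=0$, then $N\ge8$ and the singularity of $1/\eta$ is harmless.) Since $m-2+\eta/2=2S$, we obtain \eqref{h2}. $\Box$

\subsection{Self-similar solutions}
Backward self-similar solutions of \eqref{sys} correspond to solutions of \eqref{ss} that are independent of $s$.

\begin{theorem}\label{T1}
Let $p,q\ge1$, $pq>1$ and $\alpha+\beta\ge(N-2)/2$. Let $(U,V)$ be a bounded nonnegative solution of
$$
-\cL U+\alpha U=V^p,\qquad -\cL V+\beta V=U^q\qquad\mbox{in }\R^N .
$$
Assume one of the following.
\begin{itemize}
\item[{\rm(i)}] $\alpha+\beta\ge3$, which is automatic if $N\ge8$.
\item[{\rm(ii)}] $\nabla U\cdot\nabla V\ge0$, which holds if $U$ and $V$ are radially nonincreasing.
\end{itemize}
Then $(U,V)\equiv(0,0)$ or $(U,V)\equiv(\Gamma_1,\Gamma_2)$.
\end{theorem}
{\bf Proof.}
We may assume $U,V>0$. Put $J:=\av{\eta\nabla U\cdot\nabla V}$. We claim that $I\ge0$ and $J\ge0$. In case (ii) this is clear. In case (i), $I\ge0$ by \eqref{p3}. Moreover $h_p\le2$, since $p\le5/3$. By \eqref{p4} and \eqref{h0} with $\lambda=2$,
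$$
pJ\ge\av{\left(N+\varepsilon S-4h_p+\tfrac{S-1}2|y|^2\right)|\nabla U|^2/a}\ge0,
$$
because $N+\varepsilon S\ge2S+2\ge8$. This proves the claim. Now \eqref{poh} can be written as
$$
\delta^2\varepsilon I+\frac{1-\delta^2}2J+\frac\delta2\av{|y|^2Z}=0,
$$
and every term is nonnegative. If $\delta>0$, then $Z\equiv0$, and $V$ is constant by Lemma~\ref{Lcomp}. If $\delta=0$, then $U\equiv V$ and $J=0$, so $V$ is again constant. The equations now give $(U,V)\equiv(\Gamma_1,\Gamma_2)$. $\Box$

\subsection{The Liouville theorem}
We now come to the main result.

\begin{theorem}\label{T2}
Let $p,q\ge1$ and $pq>1$, and assume
\begin{equation}\label{H}
\alpha+\beta\ge\max\left\{15,\ \frac{N-2}2\right\}.
\end{equation}
Then every nonnegative ancient solution of \eqref{sys} of type~I is either zero or equal to \eqref{ode} for some $T\ge0$. If $N\ge32$, this holds for all $(p,q)$ on or below the critical hyperbola.
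\end{theorem}
The proof rests on the following estimate.

\begin{lemma}\label{Lmain}
Assume \eqref{H}. Then $\displaystyle\int_{\R}\int_{\R^N}(U_s^2+V_s^2)\rho\,dy\,ds<\infty$.
\end{lemma}
{\bf Proof.}
Put $\vartheta:=(1-\delta^2)/2$, $J:=\av{\eta\nabla U\cdot\nabla V}$ and
$$
E_0:=\av{Q_a(U_s)},\qquad E_1:=\av{\eta Q_a(\nabla U)},\qquad E_2:=\av{\eta Q_b(\nabla V)}.
$$

\noindent\emph{Step 1: Coercivity.}
We have $Q_a(U_s)\ge SU_s^2/(2a)$ and $Q_b(V_s)\ge SV_s^2/(2b)$. Hence \eqref{p1} and its counterpart for $Q_b$ give
\begin{equation}\label{c0}
E_0\le\frac{pS}{S-1}D+O(1),\qquad \av{U_s^2/a}+\av{V_s^2/b}\le\frac{2(p+q)}{S-1}D+O(1).
\end{equation}
By \eqref{num}, $h_p\le14/13$ and $h_q\le6/5$. Also
$$
m\le N\le2S+2\le\frac{32}{210}\left(\frac45S^2+2S\right)\qquad\mbox{for }S\ge15 .
$$
Since $210/178<1.18$, it follows from \eqref{p4} and \eqref{h1} that
\begin{equation}\label{c1}
E_1\le1.18\,pJ+O(1),\qquad E_2\le1.18\,qJ+O(1).
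\end{equation}

\noindent\emph{Step 2: The Pohozaev inequality.}
By \eqref{p5}, $p|K|\le2(E_0E_1)^{1/2}+O(1)$. By \eqref{p1} and \eqref{p2},
\begin{equation*}
\begin{split}
2ND-(S+1)\av{|y|^2U_sV_s}&\le\frac Np\left(2E_0+S\av{U_s^2/a}\right)+O(1)\\
&\le\frac{8(S+1)}pE_0+O(1).
\end{split}
\end{equation*}
The left side of \eqref{poh} equals $\vartheta J+\delta^2\varepsilon I+\frac\delta2\av{|y|^2Z}$. Using \eqref{Z} and \eqref{p3}, we obtain
\begin{equation}\label{c2}
\vartheta J\le\frac{4(S+1)}p(E_0E_1)^{1/2}+\frac{8(S+1)}pE_0+O(1).
\end{equation}

\noindent\emph{Step 3: The term $\av{VU_s}$.}
We multiply the first equation in \eqref{ss} by
$$
\Theta:=\frac1{2U}\,\partial_s\frac{U^2}a=\frac{U_s}a-\frac{p-1}2\,\frac{UV_s}{V^p}.
$$
Then $U\Theta$ is an $s$-derivative, $V^p\Theta=VU_s-\frac{p-1}2UV_s$, and
\begin{equation*}
\begin{split}
\nabla U\cdot\nabla\Theta={}&\frac12\,\partial_s\left(\frac{|\nabla U|^2}a-(p-1)\frac{U\,\nabla U\cdot\nabla V}{V^p}\right)\\
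&+\frac{p-1}{2V^p}\,(U\nabla U_s-U_s\nabla U)\cdot\nabla V .
\end{split}
\end{equation*}
Inequality \eqref{Z} is equivalent to
\begin{equation}\label{kap}
\frac U{V^p}\le\frac{\kappa}{\sqrt{ab}},\qquad \kappa:=\sqrt{\beta/\alpha}\le\sqrt{8/7}.
\end{equation}
By \eqref{bd} and \eqref{kap}, the flux $\Theta\nabla U$ and the functions under $\partial_s$ are $O(1+|y|^2)$, uniformly in $s$. The remaining terms are integrable by the estimates below. Thus we may integrate by parts, and we get
$$
\frac{p+1}2\av{VU_s}\simeq\av{\frac{U_s^2}a}
-\frac{p-1}2\av{\frac U{V^p}\left[U_sV_s-\Bigl(\nabla U_s-U_s\frac{\nabla U}U\Bigr)\cdot\nabla V\right]}.
$$
Together with \eqref{en} and \eqref{kap}, this gives
$$
(p+1)D\le\frac{\delta(p-1)\kappa}2\left(\av{\frac{|U_sV_s|}{\sqrt{ab}}}+W_1+W_2\right)+O(1),
$$
where
$$
W_1:=\av{\frac{|\nabla U_s||\nabla V|}{\sqrt{ab}}},\qquad
W_2:=\av{\frac{|U_s||\nabla U||\nabla V|}{U\sqrt{ab}}}.
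$$
By \eqref{c0}, the first term in the parentheses is at most $\frac{p+q}{S-1}D+O(1)$. Its contribution is therefore at most $(p-1)D+O(1)$. Since $(p-1)\kappa=(1-\delta)/\sqrt{\alpha\beta}$, we conclude that
\begin{equation}\label{c3}
D\le\frac{\delta(1-\delta)}{4\sqrt{\alpha\beta}}\,(W_1+W_2)+O(1).
\end{equation}
By \eqref{h3} for $U_s$ and \eqref{h1} for $\nabla V$,
$$
W_1\le\left(\frac{17}{13}E_0\right)^{1/2}\left(\frac5{4S^2}E_2\right)^{1/2}\le\frac{1.28}S(E_0E_2)^{1/2}.
$$
By \eqref{h2}, $\av{U_s^2/(\eta a)}\le13E_0/(12S^2)$. By the definition of $Q_b$,
$$
\av{\eta\,\frac{|\nabla U|^2}{U^2}\,\frac{|\nabla V|^2}b}\le\frac{2E_2}{(q-1)(2-q)}\le\frac{14\,\alpha}{5(1+\delta)}E_2 .
$$
Hence
$$
W_2\le\frac{1.75}S\left(\frac\alpha{1+\delta}\right)^{1/2}(E_0E_2)^{1/2}.
$$
For $0\le\delta\le1$ we have $\delta(1-\delta)\le\vartheta$ and $\delta(1-\delta)(1+\delta)^{-1/2}\le\vartheta/\sqrt2$. So \eqref{c3} and \eqref{num} give
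$$
D\le\frac{\vartheta}{4S}\left(\frac{1.28}{\sqrt{56}}+\frac{1.75}{\sqrt{15}}\right)(E_0E_2)^{1/2}+O(1)
\le\frac{5\vartheta}{32S}(E_0E_2)^{1/2}+O(1).
$$
By \eqref{c0} and $(S+1)/(S-1)\le8/7$, it follows that
\begin{equation}\label{c4}
E_0^{1/2}\le\frac{5p\,\vartheta}{28(S+1)}E_2^{1/2}+O(1).
\end{equation}

\noindent\emph{Step 4: Conclusion.}
If $\vartheta=0$, then $E_0=O(1)$ by \eqref{c4}. Let $\vartheta>0$. We insert \eqref{c4} and \eqref{c1} into \eqref{c2}. Since $pq\le9/7$, $\vartheta\le1/2$ and $S+1\ge16$, we obtain
$$
\vartheta J\le1.18\left(\frac57\sqrt{\frac97}+\frac{25}{98}\cdot\frac1{32}\cdot\frac97\right)\vartheta|J|+C\left(1+|J|^{1/2}\right).
$$
The numerical factor in front of $\vartheta|J|$ is less than $0.97$, and $J$ is bounded below by \eqref{c1}. Hence $J=O(1)$. By \eqref{c1} and \eqref{c4}, we again have $E_0=O(1)$. In both cases \eqref{p1} gives $D=O(1)$. Since $a$ and $b$ are bounded, the lemma follows from \eqref{c0}. $\Box$
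\vspace{5pt}

\noindent{\bf Proof of Theorem~\ref{T2}.}
We may assume that the solution is positive. By Lemma~\ref{Lmain} and parabolic regularity, for any $s_n\to-\infty$ a subsequence of $(U,V)(\cdot,\cdot+s_n)$ converges in $C^{2,1}_{\rm loc}$ to a bounded solution of \eqref{ss} that is independent of $s$. By Theorem~\ref{T1}~(i), the limit is $(0,0)$ or $(\Gamma_1,\Gamma_2)$. Since $U(0,s)$ is continuous, the limit is the same for all sequences.

If the limit is $(0,0)$, we apply Lemma~\ref{Lvan}~(b) with $(w_1,w_2)=(U,V)$, $c_1=a$ and $c_2=b$. This gives $U\le0$, a contradiction. So the limit is $(\Gamma_1,\Gamma_2)$.

Fix a unit vector $e$ and a number $\theta>0$, and put
$$
w_1:=-(-t)^{\alpha+1}(\partial_e^2u+\theta u_t),\qquad w_2:=-(-t)^{\beta+1}(\partial_e^2v+\theta v_t).
$$
These functions are bounded by Lemma~\ref{Lreg}. Since the nonlinearities are convex, they satisfy
$$
\cA w_1+(\alpha+1)w_1\le pa\,w_2,\qquad \cA w_2+(\beta+1)w_2\le qb\,w_1
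$$
in the variables $(y,s)$. As $s\to-\infty$, $w_2\to-\theta\beta\Gamma_2<0$ locally uniformly in $y$. Lemma~\ref{Lvan}~(a) gives $w_1,w_2\le0$. Letting $\theta\to0$, we see that $u(\cdot,t)$ and $v(\cdot,t)$ are convex. They are also bounded, and hence constant. $\Box$

\begin{remark}{\rm
(i) The condition $\alpha+\beta\ge(N-2)/2$ cannot be dropped from Theorems~\ref{T1} and \ref{T2}. For $p=q$ slightly larger than $(N+2)/(N-2)$ there are nonconstant bounded profiles (see \cite{BQ,T}).

(ii) The condition $\alpha+\beta\ge15$ comes from the method. It ensures that $q<2$, that \eqref{bd} holds, and that the factor in Step~4 is less than one.

(iii) For the scalar equation, the passage from the limit at $s=-\infty$ to the classification was carried out in \cite{MZ} by an analysis of the unstable and neutral modes. See also \cite{WWW}. Here Lemma~\ref{Lvan} replaces that analysis.}
\end{remark}

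\section{Solutions without growth conditions}
In this section we combine Theorem~\ref{T2} with the nonexistence statement in (D), taken from \cite{O}: if $N\ge2$ and $\alpha+\beta>(N-2)/2$, then the system $-\Delta u=v^p$, $-\Delta v=u^q$ has no positive classical solution in $\R^N$.

\subsection{The optimal classification}
Put $M:=u^{1/(2\alpha)}+v^{1/(2\beta)}$. The following lemma supplies the type~I bound. Its proof uses the doubling argument of Pol\'a\v{c}ik, Quittner and Souplet \cite{PQS}. The idea of bounding the dissipation from below by means of an elliptic Liouville theorem comes from the scalar theory; see \cite{Q} and \cite{GOX}.

\begin{lemma}\label{Luni}
Let $N\ge32$ and $\varepsilon>0$. There is $C=C(N,p,q)$ such that every nonnegative solution of \eqref{sys} in $\R^N\times(t_1,t_2)$ satisfies
$$
M\le C\left[(t-t_1)^{-1/2}+(t_2-t)^{-1/2}\right].
$$
\end{lemma}
{\bf Proof.}
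Suppose not. The doubling lemma \cite[Lemma~5.1]{PQS} gives solutions and points $\xi_n$ such that $M\le2M(\xi_n)$ in $P(\xi_n,n/M(\xi_n))$. Rescaling and passing to the limit, we obtain a bounded positive solution $(u,v)$ in $\R^{N+1}$. We show that this is impossible. Put $k:=2S+2>N$ and
$$
d:=\frac uv\,v_t^2,\qquad {\mathcal D}(R):=\iint_{P(0,R)}d\,dx\,dt,
$$
$$
r(\xi):=\sup\{r>0:\ M\le1/r\mbox{ in }P(\xi,r)\}.
$$

\noindent\emph{Step 1: A local energy inequality.}
The function $e:=\nabla u\cdot\nabla v-\frac{v^{p+1}}{p+1}-\frac{u^{q+1}}{q+1}$ satisfies
$$
e_t={\rm div}(u_t\nabla v+v_t\nabla u)-2u_tv_t .
$$
We apply \eqref{picone} with $\partial_t-\Delta$, $v_t$ and $u^{q-1}$ in place of $\cA$, $\Phi=\Phi'$ and $a$. Since $1<q<2$, Lemma~\ref{Lcomp} gives
$$
2q\,u_tv_t-(\partial_t-\Delta)\frac{v_t^2}{u^{q-1}}\ge(q-1)\frac{v^p}{u^q}v_t^2\ge(q-1)\frac\alpha\beta\,d .
$$
By Lemma~\ref{Lreg}, scaling and $3p(q-1)\le1$,
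$$
|e|+\frac{v_t^2}{u^{q-1}}\le Cr^{-k},\qquad |u_t\nabla v+v_t\nabla u|\le Cr^{-k-1}.
$$
Testing with a cut-off function, we obtain
\begin{equation}\label{loc}
{\mathcal D}(R)\le C\iint_{P(0,2R)}\left(R^{-2}r^{-k}+R^{-1}r^{-k-1}\right)dx\,dt .
\end{equation}

\noindent\emph{Step 2: A covering argument.}
There are $L\ge1$ and $c>0$ such that every positive solution with $M(0)=1$ and $M\le2$ in $P(0,L)$ satisfies $\iint_{P(0,L)}d\ge c$. Otherwise we obtain in the limit a positive solution in $\R^{N+1}$ with $v_t\equiv0$. Then $u^q=-\Delta v$ is also independent of $t$, which contradicts (D).

Let $r(\xi)<1/\lambda$. Then $M>\lambda$ at some point of $P(\xi,1/\lambda)$. As long as it is possible, we move from the current point $\xi'$ to a point of $P(\xi',L/M(\xi'))$ where $M>2M(\xi')$. Since $M$ is bounded, this process stops. At the last point $\xi'$ we have $M(\xi')>\lambda$, $M\le2M(\xi')$ in $P(\xi',L/M(\xi'))$, and this ball lies in $P(\xi,4L/\lambda)$. By scaling and $k>N$,
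$$
\iint_{P(\xi,4L/\lambda)}d\,dx\,dt\ge c\,M(\xi')^{k-N}\ge c\,\lambda^{k-N}.
$$
Vitali's covering lemma now gives
$$
\left|\{r<1/\lambda\}\cap P(0,2R)\right|\le C\lambda^{-k-2}\,{\mathcal D}(4R)\qquad\mbox{for }\lambda\ge2L/R .
$$

\noindent\emph{Step 3: Iteration.}
Let $\Lambda\ge2L$. We split the integral in \eqref{loc} at $r=R/\Lambda$ and use Step~2 on the set $\{r<R/\Lambda\}$. This gives
$$
{\mathcal D}(R)\le C_\Lambda R^{N-k}+\frac C\Lambda\,{\mathcal D}(4R),
$$
with $C$ independent of $\Lambda$ and $R$. By Lemma~\ref{Lreg}, $d$ is bounded, so ${\mathcal D}(R)\le CR^{N+2}$. We take $\Lambda$ so large that $C/\Lambda\le4^{-N-3}$ and iterate. We obtain ${\mathcal D}(R)\le CR^{N-k}$, which tends to zero as $R\to\infty$. Thus $d\equiv0$, and this contradicts Step~2. $\Box$

\begin{theorem}\label{T3}
Let $N\ge32$, $p,q\ge1$ and $pq>1$. The following statements are equivalent.
\begin{itemize}
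\item[{\rm(i)}] $\displaystyle\frac1{p+1}+\frac1{q+1}>\frac{N-2}N$.
\item[{\rm(ii)}] Every nonnegative classical solution of \eqref{sys} in $\R^N\times(-\infty,0)$ is either zero or equal to \eqref{ode} for some $T\ge0$.
\end{itemize}
\end{theorem}
{\bf Proof.}
Assume (i). Lemma~\ref{Luni} with $t_2=0$ and $t_1\to-\infty$ shows that every ancient solution is of type~I. Then (ii) follows from Theorem~\ref{T2}. If (i) fails, the stationary solutions in (D) violate (ii). $\Box$

\subsection{The exact blow-up rate}
Finally we apply the classification to the Cauchy problem.

\begin{theorem}\label{T4}
Let $N\ge32$, $p,q\ge1$ and $pq>1$. Let $(u,v)$ be the solution of \eqref{sys} with bounded nonnegative initial data, and suppose that it blows up at a time $T<\infty$. Assume either that $(p,q)$ lies below the critical hyperbola, or that it lies on the hyperbola and the blow-up is of type~I. Then
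$$
\lim_{t\to T}(T-t)^\alpha\|u(t)\|_\infty=\Gamma_1,\qquad \lim_{t\to T}(T-t)^\beta\|v(t)\|_\infty=\Gamma_2,
$$
and, for $j=1,2$,
$$
\lim_{t\to T}\left[(T-t)^{\alpha+\frac j2}\|\nabla^ju(t)\|_\infty+(T-t)^{\beta+\frac j2}\|\nabla^jv(t)\|_\infty\right]=0 .
$$
\end{theorem}
{\bf Proof.}
In both cases the blow-up is of type~I, by Lemma~\ref{Luni} or by assumption. Let $x_n\in\R^N$ and $\tau_n\to+0$, and put
$$
(u_n,v_n)(x,t):=(\tau_n^\alpha u,\ \tau_n^\beta v)\left(x_n+\sqrt{\tau_n}\,x,\ T+\tau_nt\right).
$$
A subsequence converges in $C^{2,1}_{\rm loc}$ to an ancient solution of type~I. By Theorem~\ref{T2}, the limit is zero or has the form \eqref{ode} with a blow-up time $T_*\ge0$. Evaluating at $(x,t)=(0,-1)$, we obtain the assertion on the derivatives. We also see that the upper limits of $(T-t)^\alpha\|u(t)\|_\infty$ and $(T-t)^\beta\|v(t)\|_\infty$ are at most $\Gamma_1$ and $\Gamma_2$.

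For each $t<T$, at least one of the inequalities
$$
(T-t)^\alpha\|u(t)\|_\infty\ge\Gamma_1,\qquad (T-t)^\beta\|v(t)\|_\infty\ge\Gamma_2
$$
holds. Otherwise $(u,v)$ would stay below a solution \eqref{ode} that blows up after $T$. Given $\tau_n\to+0$, we can therefore choose $x_n$ so that the limit is at least $\Gamma_1$ in the first component, or at least $\Gamma_2$ in the second, at $(0,-1)$. This forces $T_*=0$. Hence $(u_n,v_n)(0,-1)\to(\Gamma_1,\Gamma_2)$ along the subsequence, and the lower limits are at least $\Gamma_1$ and $\Gamma_2$. $\Box$

\begin{thebibliography}{99}
\bibitem{AHV} D. Andreucci, M. A. Herrero and J. J. L. Vel\'azquez, Liouville theorems and blow up behaviour in semilinear reaction diffusion systems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf14} (1997), 1--53.
\bibitem{BQ} C. Budd and Y.-W. Qi, The existence of bounded solutions of a semilinear elliptic equation, J. Differential Equations {\bf82} (1989), 207--218.
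\bibitem{CF} M. Chleb\'{\i}k and M. Fila, From critical exponents to blow-up rates for parabolic problems, Rend. Mat. Appl. (7) {\bf19} (1999), 449--470.
\bibitem{FS} M. Fila and Ph. Souplet, The blow-up rate for semilinear parabolic problems on general domains, NoDEA {\bf8} (2001), 473--480.
\bibitem{GNZ} T.-E. Ghoul, V. T. Nguyen and H. Zaag, Construction and stability of blowup solutions for a non-variational semilinear parabolic system, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf35} (2018), 1577--1630.
\bibitem{GK} Y. Giga and R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. {\bf38} (1985), 297--319.
\bibitem{GOX} Y. Guo, Y. Ouyang and J. Xie, An optimal Liouville theorem for the fully fractional heat equation, arXiv:2611.26767.
\bibitem{IKS} K. Ishige, T. Kawakami and M. Sier\.z\c{e}ga, Supersolutions for a class of nonlinear parabolic systems, J. Differential Equations {\bf260} (2016), 6084--6107.
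\bibitem{MZ} F. Merle and H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, Comm. Pure Appl. Math. {\bf51} (1998), 139--196.
\bibitem{O} OpenAI, The subcritical H\'enon--Lane--Emden conjecture, preprint (2026), github.com/openai/math.
\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, Duke Math. J. {\bf139} (2007), 555--579.
\bibitem{Q} P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, Duke Math. J. {\bf170} (2021), 1113--1136.
\bibitem{SZ} J. Serrin and H. Zou, Existence of positive solutions of the Lane--Emden system, Atti Sem. Mat. Fis. Univ. Modena {\bf46} (1998), suppl., 369--380.
\bibitem{S} Ph. Souplet, The proof of the Lane--Emden conjecture in four space dimensions, Adv. Math. {\bf221} (2009), 1409--1427.
\bibitem{T} W. C. Troy, The existence of bounded solutions of a semilinear heat equation, SIAM J. Math. Anal. {\bf18} (1987), 332--336.
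\bibitem{WWW} K. Wang, J. Wei and K. Wu, A Liouville theorem for supercritical Fujita equation and its applications, arXiv:2501.03574.
\bibitem{Z} H. Zaag, A Liouville theorem and blowup behavior for a vector-valued nonlinear heat equation with no gradient structure, Comm. Pure Appl. Math. {\bf54} (2001), 107--133.
\end{thebibliography}
\end{document}
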